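# A universal threshold for the renormalization of topological scattering networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Block-scattering renormalization indicates that a strongly disordered unitary network flows to a trivial or a chiral attractor, unless it is critical. This picture rests on a truncation whose error is unknown. Here we replace the truncation by a rigorous inequality. For every two-dimensional periodic network with uniformly random link phases, the mean fourth root $m(L)$ of the conductance of an $L\times3L$ block obeys $m(2L)\le320\,m(L)^2$. The constant is independent of the scale, the lattice and the scatterers. A network is localized if and only if $m(L)<1/320$ at some scale, and its three-terminal chirality then converges exponentially to an integer. Every other network conducts at all scales, and its mean-square displacement grows at least linearly along a sequence of times. Such conducting networks separate the phases of the honeycomb circulator network, and they include the self-dual Chalker–Coddington model. The results persist when structural disorder of finite range is added to the random phases.

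## I. Introduction

Networks of unitary scatterers joined by random phase links are among the simplest systems in which localization competes with topology. Chalker and Coddington (CC) used one to model the quantum Hall transition [1]. Networks of microwave circulators were later found to keep a chiral edge channel even when their link phases are completely random [2].

To explain this robustness, Zhang *et al.* introduced a real-space renormalization group (RG) that repeatedly compresses a block of the network into a three-port scatterer [3]. Numerically, the flow ends at a perfect reflector or at one of two perfect circulators, and the resulting phase boundary agrees with transfer-matrix calculations. However, the compression discards all but three channels, with no bound on the error. It therefore does not establish that the original network reaches an attractor, or that anything propagates on the phase boundary.

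Rigorous results cover parts of this picture. Localization has been proved close to decoupled limits, for the CC model [4] and recently for scattering walks on general graphs [5]. Topological indices of disordered Floquet systems are defined once localization is assumed [6]. Standard finite-volume criteria for localization have thresholds that shrink as a power of the sample size [7], whereas scaling theory predicts a fixed threshold for the conductance [8]. For Landau Hamiltonians [9] and Chern insulators [10], a jump of the index forces the time-averaged $p$th moment of position to grow at least as $T^{p/4-\kappa}$, with $\kappa\ge6$. This bound gives no growth of the mean-square displacement.

The closest work in technique is a recent preprint claiming pure point spectrum for the planar Anderson model [11]. It closes ports with a common random phase, uses resolvent bounds that are independent of dimension, and deduces Green-function decay from the vanishing of a conductivity-like energy. Its energy comparison uses the symmetry of the scattering matrix, which circulators lack.

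In this article, we derive two RG inequalities for the untruncated network. The first doubles the block size and gives a necessary and sufficient criterion for localization, with a universal threshold. The second lowers an auxiliary loss rate and shows that a network which fails the criterion cannot be subdiffusive. With a quantized chirality, they prove the existence of the three phases of Ref. [3] and of a conducting set that separates them. On that set the moments grow at least as $T^{(p-3)/2}$, which has the diffusive slope $p/2$ in place of the slope $p/4$ known for Hamiltonian models. All results are analytical.

Section II defines the networks and observables. Section III derives the RG inequality and the phase diagram, and Sec. IV treats transport. Sections V and VI cover the CC network and structural disorder, and Sec. VII concludes. The appendices prove the phase-averaging estimates, dynamical localization and quantization.

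## II. Scattering networks: from scatterers to block conductances

We divide the plane into identical cells labelled by $\mathbb Z^2$. Each cell contains unitary scatterers with $n_0$ ports in total. Links pair the ports periodically, within a cell or across a side shared by two cells. The link phases are independent and uniform on $[0,2\pi)$. The two directions of a link carry either the same phase or independent phases.

The model of Ref. [3] is the honeycomb case with reciprocal links, $n_0=6$, and one matrix $S_0\in U(3)$ at every node. Its special points are the reflector $S_R=1$ and the circulators $S_{CW}$ and $S_{CCW}$, which send each wave to the next port clockwise or counterclockwise. We do not require $S_0$ to have threefold symmetry.

A state assigns an incoming amplitude to every port. One time step is $U=\Phi V$, where $V$ is the direct sum of the scatterers and $\Phi$ propagates along the links. Cutting a link turns its two ends into open ports. For a finite piece $\Lambda$, let $U_\Lambda=\Phi_\Lambda V$ retain only the internal links, so that $\Pi=1-U_\Lambda U_\Lambda^\dagger$ projects on the open ports. The scattering matrix is

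$$
\mathcal S=\Pi VR\,\Pi,\qquad R=(1+\gamma-U_\Lambda)^{-1}. \tag{1}
$$

The physical network has $\gamma=0$. In that case $\mathcal S$ exists almost surely and is unitary.

The auxiliary loss $\gamma>0$ multiplies each scatterer $S$ by $\rho=1/(1+\gamma)$. The matrix $\rho S$ is a corner of the unitary matrix

$$
\begin{pmatrix}\rho S&\sqrt{1-\rho^2}\,S\\ \sqrt{1-\rho^2}&-\rho\end{pmatrix}.
$$

A lossy network is therefore a unitary network with additional open *loss ports*, in the spirit of Büttiker's probes [12]. With $\beta^2=(1+\gamma)^2-1$, the amplitudes into these ports are $\beta R\Pi$, and the amplitudes out of them are $\beta\Pi VR$.

Throughout, $\|\cdot\|$ is the Hilbert–Schmidt norm and $\|\cdot\|_{\rm op}$ is the operator norm. The conductance between sets of open ports is

$$
g(A\to B)=\|\mathcal S_{BA}\|^2. \tag{2}
$$

A *block* is a rectangle of cells with all its boundary ports open and with one of the four directions selected. Its length is measured along that direction. Its conductance $g$ is taken from the entrance side to the opposite, exit side. Our scaling variable is

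$$
m_\gamma(L)=\max_{\text{directions}}\ \mathbb E\,g^{1/4}\quad\text{for length }L\text{ and width }3L, \tag{3}
$$

and we write $m=m_0$. Spreading in the infinite lossless network is measured by

$$
M_p(t)=\mathbb E\sum_{x\in\text{cell }0}\ \sum_y|x-y|^p\,|U^t(y,x)|^2, \tag{4}
$$

where $|x-y|$ is the maximum-norm distance between the cells of the two ports. The letters $C$ and $c$ denote positive constants that may depend on the network.

## III. RG inequality for networks with phase-link disorder

### A. Cutting and joining blocks

Consider a finite network, sets $A$ and $B$ of open ports, and a set $X$ of links. A superscript $X$ refers to the network with these links cut, and $X$ also denotes the ports so opened. Let $\mathbb E_X$ average over the phases of $X$. Appendix A proves the cutting rules

$$
\mathbb E_X\|\mathcal S_{BA}-\mathcal S^X_{BA}\|^2=\mathbb E_X\,g(A\to B)-g^X(A\to B)\le\min\{g^X(A\to X),\,g^X(X\to B)\}, \tag{5}
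$$

$$
\mathbb E_X\,g(A\to B)^{1/4}\ge g^X(A\to B)^{1/4}. \tag{6}
$$

By Eq. (6), narrowing a block cannot increase $\mathbb E g^{1/4}$. We need three further rules, each valid for all $\gamma\ge0$.

*Screening.* Suppose that a network consists of a block $\Sigma$ and two parts with no links between them. The first part is attached only to the entrance of $\Sigma$, and the second only to its exit. Let $A$ lie in the first part or on the entrance, and let $B$ lie in the second part or on the exit. Then

$$
\mathbb E\,g(A\to B)^{1/4}\le\mathbb E\,g(\Sigma)^{1/4}. \tag{7}
$$

To see this, cut the entrance links and use the second bound in Eq. (5). This replaces $A$ by the entrance of $\Sigma$. Next cut the exit links and use the first bound, which replaces $B$ by the exit. Jensen's inequality then gives Eq. (7).

*Parallel rule.* A block of length $L$ and width at most $kL$, with integer $k\ge4$, satisfies

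$$
\mathbb E\,g^{1/4}\le(3k-8)\,m_\gamma(L). \tag{8}
$$

We may take the width equal to $kL$ and divide the block into $k$ squares. Group their entrance ports as $\{1,2\},\{3\},\dots,\{k-2\},\{k-1,k\}$. The conductance is a sum over these groups, and the fourth root is subadditive.

A group $A$ and its neighbouring squares form a window of three squares. Cut the links $X$ between this window and the rest of the block. By Eq. (5) and Jensen's inequality, the group contributes at most

$$
\mathbb E\,g(\text{window})^{1/4}+\mathbb E\,g^X(A\to X)^{1/4}.
$$

The first term is at most $m_\gamma(L)$. Each cut side of the window is screened from $A$ by a square crossed transversally, so by Eq. (7) it also contributes at most $m_\gamma(L)$. The two end groups have one cut side, and the other $k-4$ groups have two. The total number of terms is $4+3(k-4)=3k-8$.

*Series rule.* If two blocks with conductances $g_1$ and $g_2$ are joined end to end by links $X$, then

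$$
\mathbb E_X\,g^{1/4}\le\sqrt{10}\,(g_1g_2)^{1/4}. \tag{9}
$$

This is proved in Appendix A. It includes all multiple reflections between the blocks, and its constant does not depend on the number of links.

### B. Iteration and universal threshold

A block of length $2L$ and width $6L$ consists of two independent blocks of length $L$. Equation (8) bounds each of them by $10\,m_\gamma(L)$. Since $100\sqrt{10}<320$, Eq. (9) gives

$$
\boxed{\ \frac{m_\gamma(2L)}{m_*}\le\left[\frac{m_\gamma(L)}{m_*}\right]^2,\qquad m_*=\frac1{320}.\ } \tag{10}
$$

This is a wave counterpart of Kesten's rescaling inequality for crossing probabilities in percolation [13]. Equations (8) and (9) take the place of the union bound and of the product rule for independent crossings.

**Theorem 1.** *Every network of Sec. II is of exactly one of two types.*

*(i) Insulating: $m(L_0)\le q\,m_*$ for some $L_0$ and some $q<1$. Then every block of length $L\ge L_0$ and width $W$ obeys*

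$$
\mathbb E\,g^{1/4}\le(1+6W/L)\,q^{L/(2L_0)}, \tag{11}
$$

*and the infinite network is dynamically localized:*

$$
\mathbb E\sup_t|U^t(y,x)|\le Ce^{-c|x-y|}. \tag{12}
$$

*(ii) Conducting: $m(L)\ge m_*$ for every $L$.*

*Proof.* In case (i), iterating Eq. (10) gives $m(2^nL_0)\le m_*q^{2^n}$. Screen the given block by a slice of length $2^nL_0\in(L/2,L]$. If the slice is wider than three times its length, apply Eq. (8). This gives Eq. (11). Appendix B deduces Eq. (12). ∎

Theorem 3 below shows that Eq. (12) fails in case (ii). The criterion therefore detects every dynamically localized network, however close it is to a transition.

### C. Results for the attractors and the phase diagram

We first need the dependence of $m$ on the scatterers. Let two networks have the same links, and let $\delta=\|V-V'\|_{\rm op}$. Appendix A shows that

$$
|m_\gamma(L)-m'(L)|\le\left[6n_0L^2(\delta+\gamma)\right]^{1/4}. \tag{13}
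$$

In particular, the insulating networks form an open set.

To distinguish the insulators, take a square of side $L$ with three contacts, labelled 1, 2, 3 clockwise. The contacts are disjoint boundary arcs, each of length at least $L/10$. All other boundary ports are closed by mirrors through random phase links. Define the chirality $\chi_L=g(1\to2)-g(2\to1)$.

**Theorem 2.** *For every insulating network there is a nonrandom integer $\mathcal C$, independent of the contacts, such that*

$$
\mathbb E\,|\chi_L-\mathcal C|\le Ce^{-cL}. \tag{14}
$$

*The integer is locally constant on the insulating set. In the honeycomb network, $S_R$, $S_{CW}$ and $S_{CCW}$ are insulating, with $\mathcal C=0$, $+1$ and $-1$ respectively.*

The proof is given in Appendix C. It uses a finite-size form of Kitaev's flow index [14], applied to the boundary scattering matrix. Related scattering invariants appear in Ref. [15].

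The three attractors of Ref. [3] thus label three disjoint open phases of the exact network. For $\mathcal C=1$, one net unit of flux passes from each contact to the next, however long the reflecting edge between them. Moreover, **every continuous path in $U(3)$ between two of these phases contains a conducting point**, since otherwise $\mathcal C$ would be constant along the path.

Equation (13) also forces the convergence to slow down near the boundary, as observed in Ref. [3]. If $S_0$ is at distance $\delta$ from a conducting point, then $m(L)\le m_*/2$ requires

$$
L\ge\frac{m_*^2}{24}\,\delta^{-1/2}. \tag{15}
$$

## IV. Scaling analysis of transport

### A. An RG step in the loss rate

A large conductance does not directly imply a large displacement at late times, because a wave may cross a block and return. We separate the time scales by renormalizing the loss rate together with the length. Define the average over times of order $1/\gamma$, and the corresponding conductivity, by

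$$
\overline M_p(\gamma)=\gamma\sum_{t\ge0}(1+\gamma)^{-2t-2}M_p(t),\qquad\sigma(\gamma)=\gamma\,\overline M_2(\gamma).
$$

Let $P$ and $Q$ project on two sets of cells in a block, at distance at least $d$ from each other. Let $|P|$ be the number of cells in the first set. For $\gamma>0$,

$$
\mathbb E\|QRP\|^2\le|P|\,d^{-p}\,\overline M_p(\gamma)/\gamma. \tag{16}
$$

Indeed, expand the resolvent of the infinite network in powers of $U$. Averaging over the phases on the boundary of the block removes every path that leaves the block, and gives $R$. By Jensen's inequality we may therefore replace $R$ by the infinite resolvent. A common rotation of all phases then removes the cross terms between different powers of $U$, and Eq. (16) follows.

Now take a block of length $3L$ and width $9L$, and two loss rates $\gamma_1=\gamma$ and $\gamma_2=\gamma/b$ with $b>1$. Let $R_i$ be the resolvents and $\tau_i$ the transmission matrices from entrance to exit. With $\Delta=\gamma_1-\gamma_2$, the resolvent identity gives $R_2=R_1+\Delta R_1(1+\Delta R_2)R_1$. Hence

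$$
\tau_2=\tau_1+\frac{\Delta}{\beta_1^2}\,K\,(1+\Delta R_2)\,Y,
$$

where $Y=\beta_1R_1\Pi_{\rm entrance}$ and $K=\beta_1\Pi_{\rm exit}VR_1$. These two matrices are amplitudes into and out of the loss ports, so they are contractions. We also have $\Delta\le\beta_1^2$, $\Delta\le b\gamma_2$, and $\|1+\Delta R_2\|_{\rm op}\le1+\Delta/\gamma_2=b$.

Let $P$ and $Q$ project on the first and last thirds of the block. Insert $P+(1-P)$ to the left of $Y$. In the term containing $P$, insert $Q+(1-Q)$ to the right of $K$. Since $QP=0$,

$$
\|\tau_2\|\le b\Big[\|\tau_1\|+\|(1-P)Y\|+\|K(1-Q)\|+\gamma_2\|QR_2P\|\Big]. \tag{17}
$$

Each of the first three norms is the square root of a conductance at loss $\gamma_1$ that is screened by one third of the block. By Eqs. (7) and (8) with $k=9$, the mean square root of each norm is at most $19\,m_\gamma(L)$. By Eq. (16) with $|P|=9L^2$ and $d=L$, the last term has mean square at most $9\sigma(\gamma_2)$. Taking the square root of Eq. (17) and averaging, we obtain the second RG inequality,

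$$
\boxed{\ m_{\gamma/b}(3L)\le\sqrt b\,\Big[57\,m_\gamma(L)+\big(9\sigma(\gamma/b)\big)^{1/4}\Big].\ } \tag{18}
$$

### B. A minimum rate of diffusion

**Theorem 3.** *Every conducting network satisfies*

$$
\limsup_{t\to\infty}\frac{M_2(t)}t\ \ge\ D_*=\frac49\left(\frac{m_*}{200}\right)^4. \tag{19}
$$

*In addition, for every $p>0$ and all sufficiently large $T$,*

$$
\overline M_p(1/T)\ge c_p\,T^{(p-3)/2},\qquad c_p>0. \tag{20}
$$

*Proof.* Suppose that Eq. (19) fails. Since $\gamma^2\sum_tt(1+\gamma)^{-2t-2}\le1/4$, there is a $\gamma_0>0$ such that $(9\sigma(\gamma))^{1/4}\le m_*/200$ for all $\gamma\le\gamma_0$.

A path across a block of length $L$ takes at least $L-1$ steps. The Neumann series therefore gives $m_{\gamma_0}(L)\to0$ as $L\to\infty$. Choose $L_0$ with $m_{\gamma_0}(L_0)\le m_*/2$, and set

$$
L_k=48^kL_0,\qquad\gamma_k=\gamma_0/2500^k.
$$

If $m_{\gamma_k}(L_k)\le m_*/2$, four applications of Eq. (10) give $m_{\gamma_k}(16L_k)\le2^{-16}m_*$. Equation (18) with $b=2500$ then gives

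$$
m_{\gamma_{k+1}}(L_{k+1})\le50\left(\frac{57}{65536}+\frac1{200}\right)m_*<\frac{m_*}2.
$$

The bound thus holds for all $k$. But $\gamma_kL_k^2\to0$, because $48^2<2500$. Equation (13) with $\delta=0$ now implies $m(L_k)<m_*$ for large $k$, which contradicts the assumption that the network is conducting.

For Eq. (20), put $\gamma=1/T$ and $L=\lfloor c\sqrt T\rfloor$. If $c$ is small, Eq. (13) gives $m_\gamma(L)\ge m_*/2$. Hence $\mathbb Eg\ge(m_*/2)^4$ in one direction. This conductance is at most $\|QRP\|^2$, where $P$ and $Q$ now project on the first and last layers of cells. Equation (16) with $|P|=3L$ and $d=L-1$ completes the proof. ∎

Combining Eqs. (12) and (19), **if $M_2(t)=o(t)$, then $M_2(t)$ is bounded**. The constant $D_*\approx2.6\times10^{-20}$ is far from optimal, but it is the same for all networks.

## V. Application to the Chalker–Coddington network

Symmetry can identify a conducting point exactly. The CC network is a square lattice of one-way links with independent uniform phases. Vertical links run from even to odd nodes, and horizontal links run from odd to even nodes. At the self-dual point, all entries of the $2\times2$ node matrices have modulus $1/\sqrt2$.

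To fit Sec. II, regard each $2\times2$ group of nodes as a cell containing one scatterer, the direct sum of the four node matrices. Each side of a cell is crossed by two opposite one-way links, which form one link with independent phases. The four internal one-way links can be paired arbitrarily.

**Theorem 4.** *The self-dual CC network is conducting. It therefore obeys Eqs. (19) and (20).*

*Proof.* Suppose that it is insulating. Take a square of side $L$, and a one-way link $\ell$ that enters near the middle of its bottom side. Let $p$ and $p'$ be the boundary points half a lattice spacing before and after $\ell$ in clockwise order.

Let $j(p)$ be the net clockwise flux past $p$, defined in Appendix C, with each one-way link placed at its actual position. One of $p$ and $p'$ lies between two cells, so the mean flux past it tends to $\mathcal C$. The link $\ell$ injects unit flux between the two points, so $\mathbb E[j(p')-j(p)]\to1$. It follows that $\mathbb E[j(p)+j(p')]$ tends to an odd integer.

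Now keep only the nodes within horizontal distance $L/4$ of $\ell$. The proofs of Eqs. (5) and (7) apply equally to cuts of one-way links. With Eq. (11), they show that both fluxes change by exponentially small amounts in mean.

Reflection in the line of $\ell$ preserves the remaining directed graph. It also preserves the law of the transmission probabilities, because any two self-dual node matrices differ only by phases that can be absorbed into the links. The reflection exchanges $p$ and $p'$ and reverses the sense of the flux. Hence $\mathbb E[j(p)+j(p')]=0$ in the reduced sample, a contradiction. ∎

The criticality of this point has been accepted since Ref. [1]. We know of no earlier proof of a diffusive lower bound there.

## VI. RG inequality for networks with structural disorder

Let the scatterers and their connections now be random, with at most $n_0$ ports per cell. Assume that their law is invariant under translations of the cells, and that regions separated by at least $r$ layers of cells are independent. Given the structure, the link phases remain independent and uniform. Longer links of bounded length are included by inserting transparent two-port scatterers.

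The cutting, screening and series rules hold for each fixed structure. Independence between regions was used only to factorize Eq. (9), and for two distant squares in Appendix C. The latter use remains valid for large $L$.

For the former, take $L\ge3r$ and a block of length $2L+r$, whose width $3(2L+r)$ is at most $7L$. At fixed structure, apply Eq. (9) to its first $L$ layers and the remainder. Then screen the remainder by its last $L$ layers. The two end pieces are independent, so Eq. (8) with $k=7$ gives

$$
m_\gamma(2L+r)\le\sqrt{10}\,[13\,m_\gamma(L)]^2\le540\,m_\gamma(L)^2. \tag{21}
$$

Iteration along the scales $2^n(L_0+r)-r$ again gives exponential decay. In the proof of Theorem 3, choose $L_0\ge45r$ and $L_{k+1}=48L_k+45r\le49L_k$. The argument still closes, since $49^2<2500$. Theorems 1–3 therefore hold with $m_*=1/540$, with the criterion tested at $L\ge3r$, and with different constants in Eq. (11).

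This covers amorphous planar three-port networks that satisfy these assumptions and have faces of bounded size. The evaluation of $\mathcal C$ in Appendix C applies to them, so they too have three phases separated by a conducting set. Structural disorder without random phases is not covered.

## VII. Conclusions and outlook

We have shown that the localization of a two-dimensional random-phase network is decided by one block observable and one universal threshold. Below the threshold, the network reaches an integer attractor exponentially fast. If the threshold is never crossed, the network conducts at every scale and cannot be subdiffusive. This proves the existence of the phases and of the transition found numerically in Ref. [3], without truncation, and adds a lower bound on transport at the transition.

Several questions remain open. We have not located the honeycomb phase boundary, shown that the conducting set is a curve, or excluded further insulating phases. Equation (15) bounds a finite-size length and cannot discriminate between the exponents 2.43 and 3.33 reported in Ref. [3]. Equation (19) holds along a sequence of times and has no matching upper bound. Finally, since $m(L)$ is a finite-dimensional integral, evaluating it with controlled error would certify individual points of a phase diagram as insulating.

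## Appendix A: Averages over link phases

*Cutting rules.* Let $\Phi_X$ be the unitary matrix that reconnects the links $X$. Its law is unchanged on multiplication by an independent uniform phase $z$, so we may average over $z$ first. Put $a=\mathcal S^X_{XA}$, $b=\mathcal S^X_{BX}\Phi_X$ and $r=\mathcal S^X_{XX}\Phi_X$. Then

$$
\mathcal S_{BA}(z)=\mathcal S^X_{BA}+zb(1-zr)^{-1}a=\mathcal S^X_{BA}+\sum_{n\ge0}z^{n+1}br^na.
$$

Unitarity gives $b^\dagger b\le1-r^\dagger r$ and $aa^\dagger\le1-rr^\dagger$. Each inequality produces a telescoping sum, and therefore

$$
\sum_{n\ge0}\|br^na\|^2\le\min\{\|a\|^2,\|b\|^2\}.
$$

The rational function $\mathcal S_{BA}(z)$ thus has no pole in the closed unit disc, and Parseval's identity gives Eq. (5). Equation (6) is the mean-value inequality for the subharmonic function $\|\mathcal S_{BA}(z)\|^{1/2}$.

*Series rule.* Let $r$ be any contraction, let $h(w)=b(1-wr)^{-1}a$, and let $w$ be uniform on the unit circle. We claim that

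$$
\mathbb E\|h(w)\|^{1/2}\le\sqrt{10}\,\big(\|a\|\,\|b\|\big)^{1/2}. \tag{A1}
$$

Dimension-independent bounds of this kind are known [11,16,17]. We obtain the constant by a determinant argument in the manner of de Branges [16].

Fix $s>0$ and assume $a,b\ne0$. The event $\|h\|>s\|a\|\|b\|$ is unchanged by rescaling $a$ and $b$, so take $\|a\|^2=\|b\|^2=2/s$. Define

$$
H=\begin{pmatrix}0&r\\1&0\end{pmatrix},\qquad B=\begin{pmatrix}a&0\\0&b^\dagger\end{pmatrix},\qquad F(z)=B^\dagger\left[(1-zH)^{-1}-\tfrac12\right]B.
$$

Since $H$ is a contraction, $F+F^\dagger\ge0$ for $|z|<1$. The lower left block of $F$ is $zh(z^2)$. Consequently,

$$
|\det(1+F)|^2\ge\det(1+F^\dagger F)\ge1+|z|^2\|h(z^2)\|^2.
$$

The logarithm of the left side is harmonic in the disc. Its value at zero is $2\ln\det(1+B^\dagger B/2)\le\|B\|^2=4/s$. Fatou's lemma gives $\mathbb E\ln(1+\|h\|^2)\le4/s$ on the circle. Our event is $\|h\|>2$, so its probability is at most $4/(s\ln5)<5/(2s)$. Equation (A1) follows from

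$$
\int_0^\infty\min\Big\{1,\frac5{2u^2}\Big\}\,du=\sqrt{10}.
$$

For two blocks in series, let $\tau_i$ be their transmission matrices and $r_i$ their reflection matrices at the interface. Let $zD$ and $zD'$ be the forward and backward interface phases. The total transmission is $z\tau_2(1-z^2Dr_1D'r_2)^{-1}D\tau_1$. Equation (A1) with $w=z^2$ gives Eq. (9).

*Stability.* Give the two networks the same phases and the same input $u$, with loss only in the unprimed one. Their fields satisfy $\psi=u+\rho\Phi_\Lambda V\psi$ and $\psi'=u+\Phi_\Lambda V'\psi'$. The input is orthogonal to the range of $\Phi_\Lambda$, and $\Phi_\Lambda^\dagger\Phi_\Lambda=1-\Pi$. Taking the inner product of the two equations gives

$$
\|u\|^2-\langle\mathcal S'u,\mathcal Su\rangle=\langle\psi',(1-\rho V'^\dagger V)\psi\rangle.
$$

Both scattering matrices are contractions, so $\|(\mathcal S-\mathcal S')u\|^2\le2(\delta+\gamma)\|\psi\|\|\psi'\|$.

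Sum over a basis of inputs and average over a common phase on all links. Since $\Pi=1-U_\Lambda U_\Lambda^\dagger$, telescoping gives

$$
\mathbb E\sum_u\|\psi\|^2\le\mathbb E\sum_{n\ge0}\|U_\Lambda^n\Pi\|^2\le N,
$$

where $N$ is the total number of ports. The same holds for $\psi'$. By Cauchy–Schwarz, $\mathbb E\|\mathcal S-\mathcal S'\|^2\le2N(\delta+\gamma)$. Now set $N=3n_0L^2$, and use $\big|\|\tau\|^{1/2}-\|\tau'\|^{1/2}\big|\le\|\tau-\tau'\|^{1/2}$ and Jensen's inequality. This proves Eq. (13).

## Appendix B: Dynamical localization in the insulating case

We use the eigenfunction-correlator method [5,7]. Let $e$ and $e'$ be the links of the ports $x$ and $y$, with $d=|x-y|$ large. For times up to any fixed horizon, we can replace the network by a sufficiently large square closed by mirrors through random phase links. Our bound will not depend on this square, so monotone convergence removes the horizon.

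Let $P$ and $P'$ project on the two ports of $e$ and of $e'$, and let $Q=1-P$. Define

$$
G(\lambda)=P'(\lambda-QUQ)^{-1}QUP,
$$

with $\|G\|=\infty$ where the inverse does not exist. This function does not depend on the phases of $e$. For orthonormal eigenvectors $U\psi_i=\lambda_i\psi_i$, we have $P'\psi_i=G(\lambda_i)P\psi_i$ wherever $G$ is defined.

Put $\mu=\sum_i\|P\psi_i\|^2\delta_{\lambda_i}$, a measure of mass 2. Split the eigenvectors according to whether $\|G(\lambda_i)\|$ exceeds $\epsilon$. Cauchy–Schwarz gives

$$
\sup_t|U^t(y,x)|\le\sum_i\|P\psi_i\|\,|\psi_i(y)|\le2\epsilon+\mu\big(\{\|G\|>\epsilon\}\big)^{1/2}.
$$

For $n\ge1$, the moment $\operatorname{Tr}PU^n$ averages to zero over the phases of $e$. The average of $\mu$ is therefore twice the uniform measure. A common rotation of all phases shows that the law of $\|G(\lambda)\|$ is the same for all $|\lambda|=1$. Thus

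$$
\mathbb E\sup_t|U^t(y,x)|\le2\epsilon+\left[2\epsilon^{-1/2}\,\mathbb E\|G(1)\|^{1/2}\right]^{1/2}. \tag{B1}
$$

In terms of the network with both links cut, $G(1)=(1-\Phi_{e'}\mathcal S_{e'e'})^{-1}\Phi_{e'}\mathcal S_{e'e}$. Equation (A1) bounds $\mathbb E\|G(1)\|^{1/2}$ by $C\,\mathbb Eg(e\to e')^{1/4}$.

Finally, apply Eq. (5) to the boundary of the square of radius $\lfloor d/2\rfloor$ around $x$. Each of its four sides is screened from $e$ by a block of length $\lfloor d/4\rfloor$. Equation (11) gives $\mathbb E\|G(1)\|^{1/2}\le Ce^{-cd}$. Choosing $\epsilon=e^{-cd}$ in Eq. (B1) proves Eq. (12).

## Appendix C: Quantization of the chirality

Assume that the network is insulating. Write $Z\simeq Z'$ when $\mathbb E\|Z-Z'\|\le Ce^{-cL}$. The matrices below are blocks of unitary matrices of size $O(L)$. The relation is therefore preserved by fixed products and by sums of polynomially many terms.

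*Boundary flux.* First leave every boundary port of the square open. Call two ports *far* if their distance along the perimeter exceeds $L/100$. For large $L$, far ports are screened from each other by a block of length at least $L/300$. Equations (7) and (11) then give $\mathcal S_{ba}\simeq0$.

Let $J(A,B)=g(A\to B)-g(B\to A)$. For a point $p$ of the perimeter, let $j(p)$ be the sum of $J(a,b)$ over the pairs that are not far, with $a$ before $p$ and $b$ after it in clockwise order. Replacing the cutoff $L/100$ by another small fixed fraction of $L$ preserves $j(p)$ up to $\simeq$.

If $A$ is the arc from $p$ to $p'$, unitarity gives

$$
0=J(A,A^c)\simeq j(p')-j(p).
$$

We may therefore write $j_L$ for the flux past any point.

*Existence of a nonrandom limit.* Take a smaller square, of side at least $L/4$, that shares a corner with the original one. Evaluate both fluxes at that corner. The links that must be cut to isolate the smaller square are at distance at least $L/5$ from the ports involved. By Eq. (5), the two fluxes agree up to $\simeq$.

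Choosing the side $L-1$ shows that $\mathbb Ej_L$ converges exponentially to a real number $\mathcal C$. Choosing two opposite corner squares of side $\lceil L/3\rceil$ gives independent fluxes $j'\simeq j_L\simeq j''$. Since $\mathbb E|j'-\mathbb Ej''|\le\mathbb E|j'-j''|$, we obtain $j_L\simeq\mathcal C$.

*Integrality.* Divide the perimeter into six nearly equal arcs $I_1,\dots,I_6$, in clockwise order. Let $P$ project on $I_6\cup I_1\cup I_2$, let $F$ project on $I_2\cup I_3$, and put $Q=\mathcal SP\mathcal S^\dagger$. For distinct arcs $a$ and $b$, unitarity gives

$$
Q_{ab}=\sum_{k\in\{6,1,2\}}\mathcal S_{ak}(\mathcal S_{bk})^\dagger=-\sum_{k\in\{3,4,5\}}\mathcal S_{ak}(\mathcal S_{bk})^\dagger.
$$

A term is negligible unless $k$ is equal or adjacent to both $a$ and $b$. If $b\in\{2,3\}$ and $a\notin\{2,3\}$, all such $k$ belong to the same sum, so the other sum is negligible. Hence $(1-F)QF\simeq0$.

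Because $Q$ is a projection, the eigenvalues $q_i\in[0,1]$ of $FQF$ satisfy

$$
\operatorname{dist}(\operatorname{Tr}FQF,\mathbb Z)\le2\sum_iq_i(1-q_i)=2\|(1-F)QF\|^2\simeq0.
$$

Let $N_2$ be the number of ports in $I_2$. Dropping far pairs gives

$$
\begin{aligned}
\operatorname{Tr}FQF&\simeq g(I_1\to I_2)+g(I_2\to I_2)+g(I_2\to I_3),\\
N_2&\simeq g(I_1\to I_2)+g(I_2\to I_2)+g(I_3\to I_2).
\end{aligned}
$$

The difference is $J(I_2,I_3)\simeq j_L$. Thus $\mathcal C$ is an integer.

*Reflecting edges.* Now close the gaps between the contacts, and mark the resulting quantities by a prime. Split contact 1 into halves $1^-$ and $1^+$, with $1^+$ nearer to contact 2. Let $A$ and $B$ be two of the arcs $1^-,1^+,2,3$ such that no gap touches both. We claim that $\mathcal S'_{BA}\simeq\mathcal S_{BA}$.

Let $Z_A$ be the mirror links in the gaps that touch $A$, and let $Z_B$ be the other mirror links. Cut $Z_B$ first. By two applications of Eq. (5), the mean square change of $\mathcal S'_{BA}$ is at most $\mathbb E[g(A\to Z_B)+g(Z_A\to Z_B)]$. Cutting $Z_A$ next gives a mean square change of at most $\mathbb Eg(Z_A\to B)$. These three conductances involve only far pairs, which proves the claim.

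The claim applies to the pairs $(1^-,2)$, $(1^+,3)$ and $(1^-,1^+)$, in both directions, and the first two pairs are far. Using flux conservation at $1^+$,

$$
\chi_L\simeq J'(1^+,2\cup3)=J'(1^-,1^+)\simeq J(1^-,1^+)\simeq\mathcal C.
$$

This is Eq. (14).

*Local constancy and values.* By Eq. (13), the same $L_0$ and $q$ can be used throughout a neighbourhood of an insulating network. All constants above are then uniform in that neighbourhood. By Appendix A, $\mathbb Ej_L$ is continuous in the scatterers. Its locally uniform, integer-valued limit $\mathcal C$ is therefore locally constant.

At $S_R$, every wave stays on one link. At $S_{CW}$ or $S_{CCW}$, every wave stays on the boundary of one face. Thus $m(L)=0$ once $L$ is large compared with a face, and all three networks are insulating.

In these cases $j(p)$ counts, with sign, the crossings of the orbits with a segment from $p$ to the centre of the square. It therefore equals the sum of the winding numbers of the orbits around $p$. This sum is zero at $S_R$. At $S_{CW}$ each face is circled counterclockwise, and exactly one face contains $p$, so $\mathcal C=1$. Reversing the orbits gives $\mathcal C=-1$ at $S_{CCW}$. This completes the proof of Theorem 2.

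## References

[1] J. T. Chalker and P. D. Coddington, J. Phys. C **21**, 2665 (1988).

[2] Z. Zhang, P. Delplace, and R. Fleury, Nature **598**, 293 (2021).

[3] Z. Zhang, Y. Guan, J. Wang, B. Apffel, A. Bossart, H. Qin, O. V. Yazyev, and R. Fleury, *Renormalization group of topological scattering networks*, arXiv:2404.15866.

[4] J. Asch, O. Bourget, and A. Joye, J. Stat. Phys. **147**, 194 (2012).

[5] A. Joye, A. Schaefer, and S. Warzel, *Dynamical localization for general scattering quantum walks*, arXiv:2602.12760.

[6] J. Shapiro and C. Tauber, *Strongly disordered Floquet topological systems*, arXiv:1807.03251.

[7] M. Aizenman, J. H. Schenker, R. M. Friedrich, and D. Hundertmark, Commun. Math. Phys. **224**, 219 (2001).

[8] E. Abrahams, P. W. Anderson, D. C. Licciardello, and T. V. Ramakrishnan, Phys. Rev. Lett. **42**, 673 (1979).

[9] F. Germinet, A. Klein, and J. H. Schenker, Ann. of Math. **166**, 215 (2007).

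[10] G. Panati, C. Rojas-Molina, and V. Rossi, *Dynamical delocalization in disordered 2D Chern insulators*, arXiv:2604.27194.

[11] OpenAI, *Pure-point spectrum for the two-dimensional Anderson model at every positive disorder*, preprint dated 23 September 2026, github.com/openai/math.

[12] M. Büttiker, Phys. Rev. B **33**, 3020 (1986).

[13] H. Kesten, *Percolation Theory for Mathematicians* (Birkhäuser, Boston, 1982), Chap. 5.

[14] A. Kitaev, Ann. Phys. (N.Y.) **321**, 2 (2006), Appendix C.

[15] I. C. Fulga and M. Maksymenko, Phys. Rev. B **93**, 075405 (2016).

[16] L. de Branges, Amer. J. Math. **84**, 543 (1962).

[17] M. Aizenman, A. Elgart, S. Naboko, J. H. Schenker, and G. Stolz, Invent. Math. **163**, 343 (2006).
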